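\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage,cite,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{claim}[equation]{Claim}
\newtheorem*{inducedAgain}{Theorem~\ref{th:induced}}
\newtheorem*{patternAgain}{Theorem~\ref{th:pattern}}
\newtheorem*{protocolAgain}{Theorem~\ref{th:protocol}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{ques}[equation]{Question}
\newtheorem{prob}[equation]{Problem}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bw}{\mathbf{w}}

\newcommand{\inducedText}{Let $h,d\geq k\geq3$, let $H$ be a $k$-graph on $h$ vertices and let $\delta:=1/\left(2\binom{h}{k}+2\right)$. If $N$ is sufficiently large, then every $N$-vertex $k$-graph $G$ with no induced copy of $H$ satisfies
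\[b_d(G)\geq(\log N)^{1/(k-1-\delta)}.\]}

\newcommand{\patternText}{Let $d\geq k\geq3$ and let $F$ be a $k$-partite $k$-graph. There exists $c>0$ such that, if $N$ is sufficiently large, then every $N$-vertex $k$-graph $G$ which avoids $F$ satisfies
\[b_d(G)\geq c\left(\frac{\log N}{(\log\log N)^k}\right)^{1/(k-2)}.\]}

\newcommand{\protocolText}{For all $k,t\geq1$ and $q\geq2$ there exists $C$ such that the following holds. Let $|Q|=q$, let $\chi:V_1\times\cdots\times V_k\to Q$ omit some $P:[t]^k\to Q$ and let $0<\varepsilon\leq1/2$. Then there is a protocol with at most $C(\log(1/\varepsilon))^k$ rounds whose output on $v$ lies in $Q$, and differs from $\chi(v)$ for all but at most an $\varepsilon$ proportion of the inputs $v$.}

\title{Erd\H{o}s--Hajnal Theorems in Every Uniformity via Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
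Every $k$-uniform hypergraph on $N$ vertices, or its complement, contains a complete $k$-partite subgraph with parts of order $(\log N)^{1/(k-1)}$, and this is tight for random hypergraphs. Conlon, Fox and Sudakov showed that, for $k=3$, forbidding any induced subgraph increases the exponent. We prove this for every $k\geq3$ and any fixed number of parts. When the forbidden structure is a $k$-partite pattern, we determine the exponent: in the worst case it is exactly $1/(k-2)$. The proofs use an inequality for homomorphism densities which is obtained by gluing conditionally independent random variables. The main new ingredient is a number-on-the-forehead protocol which computes any hypergraph avoiding a fixed pattern, with error $\varepsilon$, using $O((\log(1/\varepsilon))^k)$ bits.
\end{abstract}

\section{Introduction}

A \emph{$k$-graph} is a $k$-uniform hypergraph. For $d\geq k$, let $K_d^{(k)}[n]$ be the $k$-graph with $d$ parts of size $n$ whose edges are the $k$-sets meeting $k$ different parts. Given a $k$-graph $G$, let $b_d(G)$ be the largest $n$ such that $G$ or its complement contains $K_d^{(k)}[n]$. A classical theorem of Erd\H{o}s~\cite{Erdos64} implies that every $k$-graph $G$ on $N$ vertices satisfies\footnote{The notation $\log$ refers to base $2$, and $[n]:=\{1,\dots,n\}$.}
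\begin{equation}\label{eq:Erdos}b_k(G)=\Omega\left((\log N)^{1/(k-1)}\right),\end{equation}
and a random $k$-graph shows that this is best possible. The same bound holds for $b_d(G)$ for every fixed $d$. For $k=3$ this is due to Conlon, Fox and Sudakov~\cite{CFS11}, and in general it follows from the recent blow-up theorem of Mubayi~\cite{Mubayi26}.

This paper concerns the extent to which \eqref{eq:Erdos} can be improved when $G$ has no induced copy of a fixed $k$-graph $H$. The question is motivated by the Erd\H{o}s--Hajnal Conjecture~\cite{ErdosHajnal89}. For graphs, Erd\H{o}s, Hajnal and Pach~\cite{EHP00} showed that $b_2(G)$ is then polynomial in $N$. For hypergraphs, R\"odl and Schacht~\cite{RodlSchacht12} improved \eqref{eq:Erdos} by a factor which tends to infinity with $N$. Conlon, Fox and Sudakov~\cite{CFS12} obtained a larger exponent for $k=3$, namely $b_3(G)\geq(\log N)^{1/2+\delta(H)}$ for some $\delta(H)>0$, and conjectured that $(\log N)^{1-o(1)}$ is the right answer in that case; see also~\cite{GHW25}. To the best of our knowledge, no improvement of the exponent was known for general $H$ when $k\geq4$. Our first result provides one in every uniformity.

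\begin{thm}\label{th:induced}\inducedText\end{thm}

Since $\delta$ does not depend on $d$, and $K_d^{(k)}[n]$ has edge density at least $1-\binom{k}{2}/d$, we immediately get the following.

\begin{cor}\label{cor:almost}
Let $H$ and $\delta$ be as in Theorem~\ref{th:induced} and let $\varepsilon>0$. If $N$ is sufficiently large, then every $N$-vertex $k$-graph with no induced copy of $H$ has a set of at least $(\log N)^{1/(k-1-\delta)}$ vertices whose edge density is at most $\varepsilon$ or at least $1-\varepsilon$.
\end{cor}

For comparison, it is shown in~\cite{CFS12} that, for $k\geq4$, forbidding an induced subgraph need not force cliques or independent sets which are appreciably larger than usual. Corollary~\ref{cor:almost} says that it always forces much larger sets which are nearly complete or nearly empty.

Our second result is the main one. It determines the exponent when the forbidden structure is itself $k$-partite, in the following sense.

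\begin{defn}
Let $F$ be a $k$-partite $k$-graph with specified parts. A $k$-graph $G$ \emph{avoids} $F$ if there is no injection $f:V(F)\to V(G)$ such that, for every set $e$ with exactly one vertex in each part of $F$, we have $f(e)\in E(G)$ if and only if $e\in E(F)$.
\end{defn}

The members of a family of $k$-graphs all avoid some fixed $F$ precisely when the family has bounded $\mathrm{VC}_{k-1}$-dimension, the higher-order analogue of VC-dimension studied in, e.g.,~\cite{CPT19,ChernikovTowsner20}.

\begin{thm}\label{th:pattern}\patternText\end{thm}

A parity construction shows that the exponent $1/(k-2)$ cannot be increased.

\begin{prop}\label{prop:sharp}
For every $k\geq3$ there is a $k$-partite $k$-graph $F$ such that, for every $N\geq3$, some $N$-vertex $k$-graph $G$ avoids $F$ and satisfies $b_k(G)\leq((k+1)\log N)^{1/(k-2)}$. Moreover, $G$ has no induced copy of the $k$-graph with $k+1$ vertices and one edge.
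\end{prop}

Thus the problem for partite patterns is settled up to a power of $\log\log N$. We do not determine the best exponent in Theorem~\ref{th:induced} for general $H$; see Section~\ref{sec:concl}.

Our approach has a parallel in the work of Behague, Morrison and Noel~\cite{BMN23} on common graphs. They count monochromatic copies of a large graph in two steps. Gluing conditionally independent copies of pieces of a random homomorphism, a technique which goes back to Kopparty and Rossman~\cite{KoppartyRossman11}, gives a binomial inequality between homomorphism densities. This is then combined with a two-colour statement about a small graph. Here, gluing gives Lemma~\ref{lem:binomial}, and the two-colour statement is Ramsey's Theorem for a bounded number of random vertices.

The difference is that we need far more monochromatic copies than a random colouring has. In a random colouring, $k$ lists of $n$ vertices span a monochromatic box with probability about $2^{-n^k}$. Lemma~\ref{lem:binomial} shows that making a Boolean function of only $k-1$ coordinates constant on such a box costs a factor of just $2^{-n^{k-1}}$. It is therefore enough to compute $G$, with small error, by a few adaptive queries to such functions. This is the number-on-the-forehead model of Chandra, Furst and Lipton~\cite{CFL83}. Throughout the paper, $V_1,V_2,\dots$ are finite non-empty sets.

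\begin{defn}
A \emph{protocol} on $V_1\times\cdots\times V_k$ has $k$ players and runs for a fixed number of rounds. On input $v=(v_1,\dots,v_k)$, in each round, each player $i$ announces one bit, which is a function of $(v_j:j\neq i)$ and the bits from earlier rounds. The \emph{output} is a function of the announced bits.
\end{defn}

Say that a colouring $\chi:V_1\times\cdots\times V_k\to Q$ \emph{omits} $P:[t]^k\to Q$ if there do not exist $x^i_1,\dots,x^i_t\in V_i$ for $i\in[k]$, not necessarily distinct, such that $\chi(x^1_{\alpha_1},\dots,x^k_{\alpha_k})=P(\alpha)$ for all $\alpha\in[t]^k$.

\begin{thm}\label{th:protocol}\protocolText\end{thm}

For $q=2$, ruling out a colour is the same as computing $\chi$. Larger values of $q$ are what make an induction on $k$ possible.

Let us describe the closest earlier work. For $k=q=2$, Theorem~\ref{th:protocol} follows from the connection between VC-dimension and one-way communication due to Kremer, Nisan and Ron~\cite{KNR99}. Chernikov and Towsner~\cite{ChernikovTowsner20} proved that hypergraphs of bounded $\mathrm{VC}_{k-1}$-dimension can be approximated by Boolean combinations of relations of smaller arity. The weak regularity lemma gives such an approximation with a number of queries which is polynomial in $1/\varepsilon$, but this is too many to reach the exponent $1/(k-2)$. The task of ruling out one answer is the elimination problem of~\cite{ABGKT01}, and is related to list learning~\cite{CharikarPabbaraju23}. Our voting rules resemble the use of advice in~\cite{ABG03}, and we amplify them by boosting~\cite{FreundSchapire96} and sample compression~\cite{LittlestoneWarmuth86}.

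On the combinatorial side, Nikiforov~\cite{Nikiforov08} proved that many copies of a graph force a large blow-up of it; see~\cite{FWZ26,GHW25} for recent quantitative work. Mubayi~\cite{Mubayi26} extended this to hypergraphs by studying the patterns formed by random lists of vertices. The lemmas of Section~\ref{sec:entropy} are a version of that method, and we claim no novelty for them.

In Section~\ref{sec:entropy}, we prove the binomial inequality and derive its consequences. In Section~\ref{sec:induced}, we combine these with weak regularity to prove Theorem~\ref{th:induced}. Section~\ref{sec:voting} contains the proof of Theorem~\ref{th:protocol}, which we use in Section~\ref{sec:pattern} to prove Theorem~\ref{th:pattern}. Proposition~\ref{prop:sharp} is proved in Section~\ref{sec:parity}, and Section~\ref{sec:concl} lists some open problems.

\section{Entropy and Gluing}
\label{sec:entropy}

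We write $\HH(X)$ for the entropy of a random variable $X$ with finite range. We use three standard facts. The entropy of $X$ is at most the logarithm of the size of its range, with equality if $X$ is uniform. The chain rule says that $\HH(R,X)=\HH(R)+\HH(X\mid R)$. Finally, $\HH(X_1,\dots,X_n\mid R)\leq\sum_a\HH(X_a\mid R)$, with equality if $X_1,\dots,X_n$ are conditionally independent given $R$. Sampling $R$, and then sampling $n$ times independently from the conditional distribution of $X$, gives the following case of the gluing lemma used in~\cite{BMN23}.

\begin{lem}\label{lem:glue}
For random variables $R$ and $X$ with finite ranges and $n\geq1$, there exist $R',X_1,\dots,X_n$ such that each $(R',X_a)$ is distributed like $(R,X)$ and
\[\HH(R',X_1,\dots,X_n)=\HH(R)+n\HH(X\mid R).\]
\end{lem}

In the rest of this section, let $\bV:=V_1\times\cdots\times V_D$.

\begin{defn}
An \emph{$n$-array} $X$ consists of a list $X^i_1,\dots,X^i_n$ of elements of $V_i$ for each $i\in[D]$, with repetitions allowed. Its \emph{transversals} are the tuples $X_\alpha:=(X^1_{\alpha_1},\dots,X^D_{\alpha_D})$ for $\alpha\in[n]^D$. For $A\subseteq\bV$, let $t_n(A)$ be the probability that every transversal of a uniformly random $n$-array lies in $A$.
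\end{defn}

In other words, $t_n(A)$ is the partite homomorphism density of $K_D^{(D)}[n]$ in $A$. The next inequality says that this hypergraph is weakly norming, which is well known; see~\cite{Hatami10,ConlonLee17}. We prove it by gluing.

\begin{lem}\label{lem:binomial}
Let $A_\alpha\subseteq\bV$ for each $\alpha\in[n]^D$. If $X$ is a uniformly random $n$-array, then
\[\PP(X_\alpha\in A_\alpha\text{ for all }\alpha)\leq\prod_{\alpha\in[n]^D}t_n(A_\alpha)^{1/n^D}.\]
\end{lem}

\begin{proof}
For a family $\mathcal{A}=(A_\alpha:\alpha\in[n]^D)$, let $\hom(\mathcal{A})$ be the number of $n$-arrays $Y$ with $Y_\alpha\in A_\alpha$ for all $\alpha$. For $i\in[D]$ and $a\in[n]$, let $\alpha^{i,a}$ be obtained from $\alpha$ by changing its $i$th coordinate to $a$, and let $\mathcal{A}^{i,a}$ be the family whose member indexed by $\alpha$ is $A_{\alpha^{i,a}}$. We claim that
\begin{equation}\label{eq:oneStep}\hom(\mathcal{A})\leq\prod_{a=1}^n\hom(\mathcal{A}^{i,a})^{1/n}.\end{equation}
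We may assume that $\hom(\mathcal{A})>0$. Let $Y$ be uniform among the arrays counted by $\hom(\mathcal{A})$, and let $R$ consist of all lists of $Y$ except the $i$th. For each $a$, apply Lemma~\ref{lem:glue} to $R$ and $Y^i_a$, and use the $n$ copies of $Y^i_a$ as a new $i$th list. In the resulting array, the transversal indexed by $\alpha$ is distributed like $Y_{\alpha^{i,a}}$. So this array is always one of those counted by $\hom(\mathcal{A}^{i,a})$, and hence
\[\log\hom(\mathcal{A}^{i,a})\geq\HH(R)+n\HH(Y^i_a\mid R).\]
The average of the right side over $a\in[n]$ is $\HH(R)+\sum_a\HH(Y_a^i\mid R)\geq\HH(Y)=\log\hom(\mathcal{A})$, which proves \eqref{eq:oneStep}.

Applying \eqref{eq:oneStep} for $i=1,\dots,D$ in turn bounds $\hom(\mathcal{A})$ by the geometric mean, over $\alpha\in[n]^D$, of the counts for the constant families with value $A_\alpha$. Now divide by the total number of $n$-arrays.
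\end{proof}

Given a partition $\mathcal{P}$ of $\bV$, the \emph{trace} of an $n$-array $X$ is the function which maps each $\alpha\in[n]^D$ to the class of $\mathcal{P}$ containing $X_\alpha$.

\begin{lem}\label{lem:trace}
Let $\mathcal{P}$ be a partition of $\bV$, let $B$ be a union of classes of $\mathcal{P}$ and let $\beta>0$. Let $\mathcal{E}$ be a non-empty set of $n$-arrays, each of which has at least $\beta n^D$ transversals in $B$. If the arrays in $\mathcal{E}$ have at most $Z$ different traces, then some class $A\subseteq B$ satisfies
\[t_n(A)\geq\left(\PP(\mathcal{E})/Z\right)^{1/\beta},\]
where $\PP(\mathcal{E})$ is the proportion of $n$-arrays which lie in $\mathcal{E}$.
\end{lem}

\begin{proof}
Let $\tau$ be the maximum of $t_n(A)$ over all classes $A\subseteq B$. The trace of some array in $\mathcal{E}$ is shared by at least a $\PP(\mathcal{E})/Z$ proportion of all $n$-arrays. Apply Lemma~\ref{lem:binomial} to this trace. At least $\beta n^D$ of the factors are at most $\tau^{1/n^D}$ and the others are at most $1$. So $\PP(\mathcal{E})/Z\leq\tau^\beta$.
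\end{proof}

\begin{cor}\label{cor:bit}
Let $A\subseteq\bV$ and let $\phi:\bV\to\{0,1\}$ depend on at most $k-1$ coordinates. There exists $A'\subseteq A$ such that $\phi$ is constant on $A'$ and $t_n(A')\geq2^{-n^{k-1}}t_n(A)$.
\end{cor}

\begin{proof}
We may assume that $A\neq\emptyset$. Partition $\bV$ into $A\cap\phi^{-1}(0)$, $A\cap\phi^{-1}(1)$ and $\bV\setminus A$. Let $\mathcal{E}$ be the set of arrays all of whose transversals lie in $A$. The trace of such an array is determined by at most $n^{k-1}$ values of $\phi$. Apply Lemma~\ref{lem:trace} with $B=A$ and $\beta=1$.
\end{proof}

We end this section with the notation used to apply these lemmas to an $N$-vertex $k$-graph $G$. Given $D\geq k$, let $V_1,\dots,V_D$ be disjoint subsets of $V(G)$ of size $M:=\lfloor N/D\rfloor$. The letter $S$ will always denote a $k$-subset of $[D]$. Let $V_S:=\prod_{i\in S}V_i$, and let $g_S:V_S\to\{0,1\}$ be the indicator function of the edges of $G$. We also regard functions on $V_S$ as functions on $\bV$. A \emph{cell} of an $n$-array $X$ is a choice of a set $S$ and a position $a_i\in[n]$ for each $i\in S$; we associate it with the tuple $(X^i_{a_i}:i\in S)\in V_S$. There are $\binom{D}{k}n^k$ cells.

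\begin{lem}\label{lem:distinct}
Let $N$ be sufficiently large in terms of $D$ and let $n$ be an even integer with $2\leq n\leq N^{1/10}$. Suppose that $A\subseteq\bV$, $I\in\binom{[D]}{d}$ and $b\in\{0,1\}$ are such that $g_S=b$ on $A$ for all $S\subseteq I$. If $t_n(A)\geq N^{-n/4}$, then $b_d(G)\geq n/2$.
\end{lem}

\begin{proof}
A list with fewer than $n/2$ distinct entries is contained in a set of size $n/2$. So the probability that a uniformly random $n$-array has such a list is at most
\[D\binom{M}{n/2}\left(\frac{n}{2M}\right)^n\leq D\left(\frac{n^2}{M}\right)^{n/2}\leq\left(2D^2N^{-4/5}\right)^{n/2}<N^{-n/4}.\]
Thus there are sets $U_i\subseteq V_i$ of size $n/2$ with $U_1\times\cdots\times U_D\subseteq A$. The sets $U_i$ for $i\in I$ are the parts of a copy of $K_d^{(k)}[n/2]$ in $G$ if $b=1$, and in its complement if $b=0$.
\end{proof}

\section{Forbidding an Induced Subgraph}
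\label{sec:induced}

In this section we prove Theorem~\ref{th:induced}. Here the queries need not be adaptive, and they are supplied by the weak regularity lemma. A \emph{cylinder intersection} in $V_S$ is a set whose indicator function has the form $\prod_{i\in S}f_i$, where each $f_i:V_S\to\{0,1\}$ is independent of coordinate $i$. Expectations are taken with respect to the uniform measure.

\begin{lem}[Frieze and Kannan~\cite{FriezeKannan99}]\label{lem:weak}
Let $g:V_S\to[0,1]$ and $\eta>0$. There is a family of at most $\eta^{-2}$ cylinder intersections such that the conditional expectation $p$ of $g$, with respect to the partition which they generate, satisfies
\[\Big|\EE\Big[(g-p)\prod_{i\in S}f_i\Big]\Big|\leq\eta\]
whenever each $f_i:V_S\to[0,1]$ is independent of coordinate $i$.
\end{lem}

\begin{proof}
Start with the empty family. Suppose that the inequality fails. The expectation is linear in each $f_i$, so it fails for the indicator function of some cylinder intersection $C$. Add $C$ to the family and let $p'$ be the new conditional expectation. Then $|\EE[(p'-p)1_C]|=|\EE[(g-p)1_C]|>\eta$, and so $\EE[(p')^2]-\EE[p^2]=\EE[(p'-p)^2]>\eta^2$. This can happen at most $\eta^{-2}$ times.
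\end{proof}

\begin{inducedAgain}\inducedText\end{inducedAgain}

\begin{proof}
By Ramsey's Theorem, we can choose $D$ such that every $3$-colouring of the $k$-subsets of $[D]$ has a monochromatic set of size $\max\{d,h\}$. Use the notation of Section~\ref{sec:entropy}, and define
\[m:=\binom{h}{k},\qquad n:=2\left\lceil(\log N)^{1/(k-1-\delta)}\right\rceil,\qquad\rho:=n^{-1/(2m+1)},\qquad\eta:=\frac{\rho^m}{4m\binom{D}{h}}.\]
Implicit constants may depend on $k,h$ and $d$. For each $S$, let $p_S$ be the function obtained by applying Lemma~\ref{lem:weak} to $g_S$, and let
\[\psi_S:=\begin{cases}0&\text{if }p_S\leq\rho,\\1&\text{if }p_S\geq1-\rho,\\ *&\text{otherwise.}\end{cases}\]
Say that $\psi_S$ \emph{errs} at a point if its value there is in $\{0,1\}$ and differs from that of $g_S$. Since $p_S$ is a conditional expectation of $g_S$, the probability that $\psi_S$ errs at a random point is at most $\rho$.

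Let $B$ be the set of $v\in\bV$ such that no $\psi_S$ errs at $v$, and there is no $J\in\binom{[D]}{h}$ with $\psi_S(v)=*$ for all $S\subseteq J$.

\begin{claim}\label{claim:half}
$|B|\geq|\bV|/2$.
\end{claim}

\begin{proof}[Proof of Claim]
Fix $J\in\binom{[D]}{h}$ and identify $V(H)$ with $J$. For $S\subseteq J$, let $(\tilde g_S,\tilde p_S)$ be $(g_S,p_S)$ if $S\in E(H)$ and $(1-g_S,1-p_S)$ otherwise. As $G$ has no induced copy of $H$, the product $\prod_{S\subseteq J}\tilde g_S$ is identically zero.

Replace the factors $\tilde g_S$ by $\tilde p_S$ one at a time. When we replace the factor indexed by $S$, every other factor is independent of some coordinate in $S$. So, after fixing the coordinates outside $S$, Lemma~\ref{lem:weak} shows that the expectation changes by at most $\eta$. Hence $\EE\prod_{S\subseteq J}\tilde p_S\leq m\eta$. At a point where $\psi_S=*$ for all $S\subseteq J$, this product is at least $\rho^m$. The proportion of such points is therefore at most $m\eta\rho^{-m}=1/\big(4\binom{D}{h}\big)$.

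Summing over $J$ excludes at most a quarter of $\bV$. The errors exclude a proportion of at most $\binom{D}{k}\rho$, which is less than $1/4$ for large $N$.
\end{proof}

Let $\mathcal{P}$ be the partition of $\bV$ which records, for every $S$, the value of $\psi_S$ and whether $\psi_S$ errs. Then $B$ is a union of classes. Let $L:=\binom{D}{k}n^k$, and let $\mathcal{E}$ be the set of $n$-arrays which have at least $n^D/4$ transversals in $B$ and at most $6\rho L$ cells at which the corresponding $\psi_S$ errs. By Claim~\ref{claim:half} and Markov's Inequality, the first condition holds with probability at least $1/3$. The second fails with probability at most $1/6$. So $\PP(\mathcal{E})\geq1/6$.

Next, we count the traces of the arrays in $\mathcal{E}$. Each $\psi_S$ is determined by at most $k\eta^{-2}$ Boolean functions, each depending on at most $k-1$ coordinates. So the values of the functions $\psi_S$ on all cells of an array are determined by $O(\eta^{-2}n^{k-1})$ bits. The set of erroneous cells has size at most $6\rho L$, so there are $2^{O(\rho\log(1/\rho)L)}$ choices for it. These data determine the trace. Thus the number $Z$ of traces satisfies
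\[\log Z=O\left(\rho^{-2m}n^{k-1}+\rho\log(1/\rho)n^k\right)=O\left(n^{k-1/(2m+1)}\log n\right)=o\left(n^{k-\delta}\right)=o(n\log N).\]
By Lemma~\ref{lem:trace} with $\beta=1/4$, some class $A\subseteq B$ satisfies $t_n(A)\geq(6Z)^{-4}\geq N^{-n/4}$.

Each $\psi_S$ is constant on $A$, and these constants form a $3$-colouring of the $k$-subsets of $[D]$. Take a monochromatic set of size $\max\{d,h\}$. As $A\subseteq B$, its colour is some $b\in\{0,1\}$, and no $\psi_S$ errs on $A$. So, if $I$ is any $d$-subset of this set, then $g_S=b$ on $A$ for all $S\subseteq I$. Lemma~\ref{lem:distinct} gives $b_d(G)\geq n/2$, as required.
\end{proof}

\section{Voting Rules and Protocols}
\label{sec:voting}

Our goal in this section is to prove Theorem~\ref{th:protocol} by induction on $k$. Write an input as $(y,x)$, where $x$ is the last coordinate. For any $t$ values $w_1,\dots,w_t$ of the last coordinate, the inductive hypothesis lets the first $k-1$ players rule out one possibility for the vector $(\chi(y,w_1),\dots,\chi(y,w_t))$. The last player sees $y$, and so can reveal $\chi(y,w)$ for any publicly known $w$. The following example shows how to combine these two abilities.

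\begin{ex}
Let $q=t=2$ and fix $y$. Suppose that, for every pair $(w_1,w_2)$, we can name a vector $(\phi_1,\phi_2)$ which differs from $(\chi(y,w_1),\chi(y,w_2))$. Choose $w_1$ and $w_2$ independently from the same distribution. If $\phi_1=\chi(y,w_1)$ is unlikely, then putting $x$ in the first position and taking $\phi_1$ usually rules out a colour for $\chi(y,x)$ correctly. If it is not unlikely, then we put $x$ in the second position and ask the last player for $\chi(y,w_1)$. Whenever the answer equals $\phi_1$, we know that $\chi(y,x)\neq\phi_2$.
\end{ex}

We now set this up in general. Let $k\geq2$, $Y:=V_1\times\cdots\times V_{k-1}$ and $W:=V_k$, and let $\chi:Y\times W\to Q$ with $|Q|=q$. For $\bw=(w_1,\dots,w_t)\in W^t$, define $\chi_\bw:Y\to Q^t$ by
\[\chi_\bw(y):=(\chi(y,w_1),\dots,\chi(y,w_t)).\]
Suppose that we are given a function $\Pi_\bw:Y\to Q^t$ for each $\bw\in W^t$.

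\begin{defn}
A \emph{rule} is a pair $(j,\bw)\in[t]\times W^t$. Given $(y,x)\in Y\times W$, let $\bw'$ be obtained from $\bw$ by replacing its $j$th entry with $x$, and let $\phi:=\Pi_{\bw'}(y)$. If $\phi_i=\chi(y,w_i)$ for all $i<j$, then the rule \emph{votes} for the colour $\phi_j$ at $(y,x)$. Otherwise it \emph{abstains}. A sequence of rules \emph{elects} the colour with the most votes, where ties are broken by a fixed order on $Q$. The sequence \emph{succeeds} at $(y,x)$ if the elected colour is not $\chi(y,x)$.
\end{defn}

The key lemma says that logarithmically many rules suffice to succeed on a given finite set.

\begin{lem}\label{lem:vote}
Let $s\geq2$, let $y\in Y$ and let $U$ be a non-empty subset of $W$ with $|U|\leq s$. Suppose that $\Pi_\bw(y)\neq\chi_\bw(y)$ for all $\bw\in U^t$. Then there is a sequence of $\lceil q^{2t+2}\ln s\rceil$ rules from $[t]\times U^t$ which succeeds at $(y,x)$ for every $x\in U$.
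\end{lem}

\begin{proof}
Define the \emph{score} of a rule at $x$ to be $0$ if it abstains at $(y,x)$, to be $1-q$ if it votes for $\chi(y,x)$ and to be $1$ if it votes for another colour. If a sequence of rules has positive total score at $x$, then $\chi(y,x)$ receives less than a $1/q$ proportion of the votes cast, and so it is not elected.

Let $\lambda$ be any probability distribution on $U$, and let $\bw$ have independent entries with distribution $\lambda$. For $0\leq j\leq t$, let $p_j$ be the probability that $\Pi_\bw(y)$ and $\chi_\bw(y)$ agree in their first $j$ coordinates. Then $p_0=1$ and, by hypothesis, $p_t=0$. If $x$ is a further independent sample from $\lambda$, then replacing the $j$th entry of $\bw$ with $x$ does not change its distribution. So the rule $(j,\bw)$ votes with probability $p_{j-1}$ and votes for $\chi(y,x)$ with probability $p_j$. Its expected score is therefore $p_{j-1}-qp_j$. Now,
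\[\sum_{j=1}^tq^{j-1}(p_{j-1}-qp_j)=p_0-q^tp_t=1\qquad\text{and}\qquad\sum_{j=1}^tq^{j-1}\leq q^t.\]
Hence some rule in $[t]\times U^t$ has average score at least $q^{-t}$ with respect to $\lambda$.

Since $\lambda$ was arbitrary, the Minimax Theorem gives a distribution on $[t]\times U^t$ whose expected score is at least $q^{-t}$ at every $x\in U$. Sample $R:=\lceil q^{2t+2}\ln s\rceil$ rules independently from it. Scores lie in an interval of length $q$. So, by Hoeffding's Inequality, the total score at a given $x$ fails to be positive with probability at most $\exp(-2Rq^{-2t-2})\leq s^{-2}$. A union bound over $x\in U$ completes the proof.
\end{proof}

\begin{protocolAgain}\protocolText\end{protocolAgain}

\begin{proof}
If $k=1$, then some colour is not used by $\chi$, since otherwise every $P$ would occur. A protocol with no rounds outputs that colour.

Now let $k\geq2$. Implicit constants may depend on $k,q$ and $t$. By increasing $C$, we may assume that $\varepsilon$ is sufficiently small. Define
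\[s:=\lceil\varepsilon^{-2}\rceil,\qquad R:=\lceil q^{2t+2}\ln s\rceil=O(\log(1/\varepsilon)),\qquad\varepsilon':=\frac{\varepsilon}{3s^t}.\]
Define $P^*:[t]^{k-1}\to Q^t$ by $P^*(\alpha):=(P(\alpha,1),\dots,P(\alpha,t))$. For every $\bw\in W^t$, the colouring $\chi_\bw$ omits $P^*$, because an occurrence of $P^*$ together with the list $\bw$ would be an occurrence of $P$ in $\chi$. Apply the inductive hypothesis with $q^t$ colours. For each $\bw$, we get a protocol on $Y$ whose output $\Pi_\bw(y)$ equals $\chi_\bw(y)$ for at most an $\varepsilon'$ proportion of $y\in Y$. We may assume that all of these protocols have the same number $r$ of rounds, where $r=O((\log(1/\varepsilon))^{k-1})$. Define rules using the functions $\Pi_\bw$.

A \emph{code} is a sequence of $R$ elements of $[t]\times[s]^t$. Given a list $u=(u_1,\dots,u_s)\in W^s$, a code specifies a sequence of $R$ rules, by replacing each index $i\in[s]$ with $u_i$. Say that a code is \emph{accurate} for $(u,y)$ if this sequence succeeds at $(y,x)$ for all but at most an $\varepsilon/3$ proportion of $x\in W$.

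\begin{claim}\label{claim:list}
There is a list $u$ such that, for all but at most a $2\varepsilon/3$ proportion of $y\in Y$, some code is accurate for $(u,y)$.
\end{claim}

\begin{proof}[Proof of Claim]
Choose $u\in W^s$ and $y\in Y$ independently and uniformly, and let $U:=\{u_1,\dots,u_s\}$. For each fixed $u$, the probability that $\Pi_\bw(y)=\chi_\bw(y)$ for some $\bw\in U^t$ is at most $s^t\varepsilon'=\varepsilon/3$. So, by Lemma~\ref{lem:vote}, with probability at least $1-\varepsilon/3$ there is a code whose rules succeed at $(y,u_i)$ for all $i\in[s]$.

Now fix $y$ and a code. The code names at most $tR$ indices, and we condition on the corresponding entries of $u$. This determines the rules, and hence the set of $x\in W$ such that they do not succeed at $(y,x)$. If the code is not accurate, then this set has density greater than $\varepsilon/3$. In that case, the remaining entries of $u$ all miss it with probability at most $\exp(-\varepsilon(s-tR)/3)$. So the probability that some inaccurate code succeeds at every $(y,u_i)$ is at most
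\[(ts^t)^R\exp(-\varepsilon(s-tR)/3)\leq\exp\left(O\left((\log(1/\varepsilon))^2\right)-\frac{1}{3\varepsilon}\right)\leq\frac{\varepsilon}{3}.\]
Thus an accurate code exists with probability at least $1-2\varepsilon/3$. The claim follows by averaging over $u$.
\end{proof}

Fix such a list $u$. For each $y$, choose a code which is accurate for $(u,y)$ if there is one, and an arbitrary code otherwise. On input $(y,x)$, the players proceed as follows; a player with nothing to say announces $0$.

First, player $k$, who sees $y$, announces the code chosen for $y$ and the colour $\chi(y,u_i)$ for each index $i$ named in it. This takes $O(R\log s)$ rounds.

Next, the $R$ rules are treated one after another. Let $(j,\bw)$ be the current rule. Each of the players $1,\dots,k-1$ sees $x$, and so knows the tuple $\bw'$ obtained by replacing the $j$th entry of $\bw$ with $x$. Player $i$ also sees every coordinate of $y$ except the $i$th. These players can therefore run the protocol for $\bw'$ on $y$, in $r$ rounds. Its output $\Pi_{\bw'}(y)$ is determined by $\bw'$ and the announced bits, and player $1$ announces it in $\lceil t\log q\rceil$ further rounds.

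The announced bits now determine the vote of every rule, and the output is the elected colour. By Claim~\ref{claim:list}, the output equals $\chi(y,x)$ for at most a $2\varepsilon/3+\varepsilon/3=\varepsilon$ proportion of the inputs. The number of rounds is $O(R(\log s+r))=O((\log(1/\varepsilon))^k)$.
\end{proof}

\section{Avoiding a Partite Pattern}
\label{sec:pattern}

We now feed Theorem~\ref{th:protocol} into Corollary~\ref{cor:bit}, one announced bit at a time.

\begin{patternAgain}\patternText\end{patternAgain}

\begin{proof}
Choose $D$ such that every $2$-colouring of the $k$-subsets of $[D]$ has a monochromatic set of size $d$, and use the notation of Section~\ref{sec:entropy}. By adding vertices to $F$, we may assume that each of its parts is a copy of $[t]$.

We first check that each $g_S$ omits a fixed pattern, even when repeated vertices are allowed. Define $P:[2t]^k\to\{0,1\}$ as follows. On $[t]^k$, let $P$ be the indicator function of $E(F)$. For $\alpha\notin[t]^k$, let $P(\alpha)=1$ if and only if all coordinates of $\alpha$ are congruent modulo $t$. Take distinct $a,a'\in[t]$ and $i\in[k]$, and set all coordinates other than the $i$th to $t+a$. Then $P$ equals $1$ if the $i$th coordinate is $a$ and $0$ if it is $a'$. So, in any occurrence of $P$ in $g_S$, the first $t$ entries of each list are distinct. The sets $V_i$ are disjoint, so these entries contradict the assumption that $G$ avoids $F$. Thus $g_S$ omits $P$.

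Let $c\leq1/4$ be a small positive constant and let $n$ be the largest even integer satisfying
\[n\leq4c\left(\frac{\log N}{(\log\log N)^k}\right)^{1/(k-2)}.\]
For large $N$, the number $n/2$ is at least the bound in the theorem, and $2\leq n\leq\log N$. Apply Theorem~\ref{th:protocol} to each $g_S$ with $q=2$ and $\varepsilon=1/\big(2\binom{D}{k}n^k\big)$. This gives protocols with at most $r$ rounds, where $r=O((\log n)^k)$. Let $A_0$ be the set of $v\in\bV$ such that, for every $S$, the protocol for $g_S$ outputs $1-g_S(v)$. Each cell of a uniformly random $n$-array is a uniformly random point of the corresponding $V_S$. So, by a union bound over the cells,
\[t_n(A_0)\geq1/2.\]

List all of the bits announced in these protocols, keeping the bits of each protocol in the order of their rounds. There are $\ell\leq\binom{D}{k}kr$ of them. We construct $A_0\supseteq A_1\supseteq\cdots\supseteq A_\ell$ such that the first $i$ bits are constant on $A_i$ and $t_n(A_i)\geq2^{-n^{k-1}}t_n(A_{i-1})$. Suppose that $A_{i-1}$ has been constructed. Since the earlier bits are constant on $A_{i-1}$, the $i$th bit agrees on $A_{i-1}$ with a function of at most $k-1$ coordinates. So Corollary~\ref{cor:bit} provides $A_i$.

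Let $A:=A_\ell$. For a constant $C'$ depending only on $k,d$ and $F$, we have
\[\log\frac{1}{t_n(A)}\leq1+\ell n^{k-1}\leq C'n^{k-1}(\log n)^k\leq C'(4c)^{k-2}n\log N.\]
If $c$ is small enough, then $t_n(A)\geq N^{-n/4}$. Every protocol has constant output on $A$ and $A\subseteq A_0$, so every $g_S$ is constant on $A$. By the choice of $D$, there exist $I\in\binom{[D]}{d}$ and $b\in\{0,1\}$ such that $g_S=b$ on $A$ for all $S\subseteq I$. Lemma~\ref{lem:distinct} gives $b_d(G)\geq n/2$.
\end{proof}

\section{A Parity Construction}
\label{sec:parity}

The construction is the standard one of lifting a random hypergraph of smaller uniformity.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $\Gamma$ be a uniformly random $(k-1)$-graph on $[N]$, and let $G$ consist of the $k$-sets which contain an odd number of edges of $\Gamma$. Within a $(k+1)$-set, each $(k-1)$-set lies in exactly two $k$-sets. So every $(k+1)$-set spans an even number of edges of $G$, which proves the ``moreover'' part.

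Let $t:=k+1$. Given $k$ disjoint ordered sets of $t$ vertices, the edges of $G$ which meet all of them are determined by the status in $\Gamma$ of $kt^{k-1}$ sets, in a way which does not depend on $\Gamma$ or $N$. Since $2^{kt^{k-1}}<2^{t^k}$, some $k$-partite $k$-graph $F$ with parts of size $t$ can never arise. So $G$ always avoids $F$.

Finally, let $n:=\lceil((k+1)\log N)^{1/(k-2)}\rceil$. Fix disjoint $n$-sets $U_1,\dots,U_{k-1}$ and a vertex $w$ outside them, and condition on the edges of $\Gamma$ containing $w$. For $u_i\in U_i$, the status of $\{u_1,\dots,u_{k-1},w\}$ in $G$ is then determined by that of $\{u_1,\dots,u_{k-1}\}$ in $\Gamma$. These $n^{k-1}$ statuses are independent and uniform, so they all agree with probability $2^{1-n^{k-1}}\leq2N^{-(k+1)n}$. There are at most $N^{kn}$ choices of $U_1,\dots,U_{k-1}$ and $w$. Therefore $b_k(G)<n$ with probability at least $1-2N^{-n}>0$.
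\end{proof}

\section{Conclusion}
\label{sec:concl}

Theorem~\ref{th:induced} shows that the exponent in \eqref{eq:Erdos} improves for every forbidden induced subgraph, and Proposition~\ref{prop:sharp} shows that it cannot always be raised beyond $1/(k-2)$. Theorem~\ref{th:pattern} attains this value for partite patterns. It is natural to ask whether it can be attained in general.

\begin{ques}\label{ques:general}
Let $k\geq4$ and let $H$ be a $k$-graph. Does every $N$-vertex $k$-graph $G$ with no induced copy of $H$ satisfy $b_k(G)\geq(\log N)^{1/(k-2)-o(1)}$?
\end{ques}

We do not even know whether $\delta$ in Theorem~\ref{th:induced} can be taken to depend only on $k$. The argument of Section~\ref{sec:voting} does not seem to apply. It uses the fact that one player knows, for every $x$, which answers are correct. When $H$ is a clique, the corresponding task is to identify a non-edge among several overlapping $k$-sets, and no player has this knowledge.

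For partite patterns, the remaining gap is a power of $\log\log N$. Any reduction of the exponent $k$ in Theorem~\ref{th:protocol} would carry over to Theorem~\ref{th:pattern}.

\begin{prob}
Determine the optimal power of $\log(1/\varepsilon)$ in Theorem~\ref{th:protocol} and the optimal power of $\log\log N$ in Theorem~\ref{th:pattern}.
\end{prob}

\begin{thebibliography}{99}

\bibitem{ABGKT01} A.~Ambainis, H.~Buhrman, W.~Gasarch, B.~Kalyanasundaram and L.~Torenvliet. The communication complexity of enumeration, elimination, and selection. \emph{J. Comput. System Sci.}, 63:148--185, 2001.

\bibitem{ABG03} A.~Amir, R.~Beigel and W.~Gasarch. Some connections between bounded query classes and non-uniform complexity. \emph{Inform. and Comput.}, 186:104--139, 2003.

\bibitem{BMN23} N.~Behague, N.~Morrison and J.~A. Noel. Off-diagonal commonality of graphs via entropy. arXiv:2307.03788, 2023.

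\bibitem{CFL83} A.~K. Chandra, M.~L. Furst and R.~J. Lipton. Multi-party protocols. In \emph{Proceedings of STOC}, 1983.

\bibitem{CharikarPabbaraju23} M.~Charikar and C.~Pabbaraju. A characterization of list learnability. In \emph{Proceedings of STOC}, 2023.

\bibitem{CPT19} A.~Chernikov, D.~Palac\'in and K.~Takeuchi. On $n$-dependence. \emph{Notre Dame J. Form. Log.}, 60:195--214, 2019.

\bibitem{ChernikovTowsner20} A.~Chernikov and H.~Towsner. Hypergraph regularity and higher arity VC-dimension. arXiv:2010.00726, 2020.

\bibitem{CFS11} D.~Conlon, J.~Fox and B.~Sudakov. Large almost monochromatic subsets in hypergraphs. \emph{Israel J. Math.}, 181:423--432, 2011.

\bibitem{CFS12} D.~Conlon, J.~Fox and B.~Sudakov. Erd\H{o}s--Hajnal-type theorems in hypergraphs. \emph{J. Combin. Theory Ser. B}, 102:1142--1154, 2012.

\bibitem{ConlonLee17} D.~Conlon and J.~Lee. Finite reflection groups and graph norms. \emph{Adv. Math.}, 315:130--165, 2017.

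\bibitem{Erdos64} P.~Erd\H{o}s. On extremal problems of graphs and generalized graphs. \emph{Israel J. Math.}, 2:183--190, 1964.

\bibitem{ErdosHajnal89} P.~Erd\H{o}s and A.~Hajnal. Ramsey-type theorems. \emph{Discrete Appl. Math.}, 25:37--52, 1989.

\bibitem{EHP00} P.~Erd\H{o}s, A.~Hajnal and J.~Pach. A Ramsey-type theorem for bipartite graphs. \emph{Geombinatorics}, 10:64--68, 2000.

\bibitem{FWZ26} J.~Fox, Y.~Wigderson and Y.~Zhou. Finding blowups one vertex at a time. arXiv:2605.23301, 2026.

\bibitem{FreundSchapire96} Y.~Freund and R.~E. Schapire. Game theory, on-line prediction and boosting. In \emph{Proceedings of COLT}, 1996.

\bibitem{FriezeKannan99} A.~Frieze and R.~Kannan. Quick approximation to matrices and applications. \emph{Combinatorica}, 19:175--220, 1999.

\bibitem{GHW25} A.~Gir\~ao, Z.~Hunter and Y.~Wigderson. Blowups of triangle-free graphs. \emph{Adv. Comb.}, Paper No.~10, 2025.

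\bibitem{Hatami10} H.~Hatami. Graph norms and Sidorenko's conjecture. \emph{Israel J. Math.}, 175:125--150, 2010.

\bibitem{KoppartyRossman11} S.~Kopparty and B.~Rossman. The homomorphism domination exponent. \emph{European J. Combin.}, 32:1097--1114, 2011.

\bibitem{KNR99} I.~Kremer, N.~Nisan and D.~Ron. On randomized one-round communication complexity. \emph{Comput. Complexity}, 8:21--49, 1999.

\bibitem{LittlestoneWarmuth86} N.~Littlestone and M.~K. Warmuth. Relating data compression and learnability. Manuscript, 1986.

\bibitem{Mubayi26} D.~Mubayi. Large blow-ups of uniform hypergraphs. arXiv:2611.33108, 2026.

\bibitem{Nikiforov08} V.~Nikiforov. Graphs with many $r$-cliques have large complete $r$-partite subgraphs. \emph{Bull. Lond. Math. Soc.}, 40:23--25, 2008.

\bibitem{RodlSchacht12} V.~R\"odl and M.~Schacht. Complete partite subgraphs in dense hypergraphs. \emph{Random Structures Algorithms}, 41:557--573, 2012.

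\end{thebibliography}

\end{document}
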